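\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\title[Symmetry-breaking bifurcation of static black holes]{The symmetry-breaking bifurcation of static black holes in the electroweak theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Israel's theorems, a static black hole in vacuum or electrovacuum is spherically symmetric and is determined by its mass and charge. In 1995 Ridgway \& Weinberg concluded from formal perturbation theory that charged vector bosons should allow static black holes with no rotational symmetry. Axisymmetric examples were later computed numerically. To our knowledge, no existence proof has been given for a non-spherical, asymptotically flat, static black hole with a connected horizon in four dimensions.

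We give such a proof for the Einstein equations coupled to the electroweak fields. Infinitely many curves of black holes without rotational symmetry bifurcate from the magnetic Reissner--Nordstr\"om branch as it approaches its extreme member. We follow these curves far enough to show that infinitely many of their members have exactly the same mass and charge, and that some have mass below the extreme value. The precise statement is Theorem \ref{Tmain}.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

We study static, asymptotically flat black holes in four dimensions. The matter is the bosonic electroweak sector of the Standard Model, minimally coupled to gravity.

The theory of static black holes begins with Israel \cite{Is}, who showed that in vacuum and electrovacuum they are spherically symmetric. With later refinements, this identifies every such black hole with a non-degenerate horizon as a Schwarzschild or Reissner--Nordstr\"om solution. See the survey \cite{CCH}, and \cite{HKWX} for recent progress in the rotating case. Uniqueness fails for Yang--Mills fields, as was found numerically by Bizo\'n \cite{Bi} and proved by Smoller, Wasserman \& Yau \cite{SWY}. These solutions are still spherically symmetric, and are obtained from ordinary differential equations.

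Lee, Nair \& Weinberg \cite{LNW} observed that a small magnetic black hole is unstable in the presence of a charged massive vector field. Except for one value of the charge, the unstable modes are not spherically symmetric. This led Ridgway \& Weinberg \cite{RW1,RW2} to ask whether all static black holes are spherical, and to construct formal expansions of solutions with no rotational symmetry. Static axisymmetric black holes were computed by Kleihaus \& Kunz \cite{KK}, and non-spherical ones with a non-minimally coupled scalar by Herdeiro, Radu, Sanchis-Gual \& Font \cite{HRSF}. For the electroweak theory, Maldacena \cite{Ma} predicted a non-spherical condensate around magnetic black holes which lowers their mass. Gervalle \& Volkov \cite{GV} computed axisymmetric solutions of this kind.

The rigorous results we know of concern other settings. Chodosh \& Shlapentokh-Rothman \cite{CS} obtained rotating, axisymmetric black holes with scalar hair by bifurcation from Kerr. With a negative cosmological constant, static black holes without symmetry can be produced by deforming the conformal infinity \cite{ACD}. Delay \cite{De} recently found a symmetry-breaking bifurcation of anti-de Sitter black holes in dimension nine. Gardner \& Sigal \cite{GS} proved the bifurcation of electroweak vortex lattices in flat space.

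\subsection{The method}

We start from the argument by which Kozlov \cite{Ko} obtained subharmonic Stokes waves; it goes back to Plotnikov \cite{Pl} and Buffoni, Dancer \& Toland \cite{BDT}. Near the crest of an extreme wave the linearized problem is scale invariant, and has solutions oscillating in the logarithm of the distance \cite{KL}. Hence the number of negative eigenvalues is unbounded along a branch approaching that wave, and there are infinitely many bifurcation points. A decomposition by symmetry then shows that they break the symmetry of the branch.

Here the branch is the Reissner--Nordstr\"om family. The long throat of a nearly extreme black hole takes the place of the crest, and a dihedral symmetry class takes the place of the multiple period. In this class the zero eigenvalues are simple, so we can bifurcate in the manner of Crandall \& Rabinowitz \cite{CR}. Oscillation in the throat is familiar to physicists. It is used to predict instabilities in \cite{DR}, and towers of symmetric solutions produced by it are discussed in \cite{BFM,ILMS}.

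Local bifurcation alone does not compare different curves, and the main work is to control their length. We prove that the linearized Einstein--Maxwell operator is invertible uniformly up to the extreme limit. Consequently the curve born at surface gravity $\kappa$ continues up to an amplitude $t$ which is a negative power of $\log(1/\kappa)$. It starts at a mass exceeding the extreme mass by $O(\kappa^2)$, and along it the mass drops by at least $c\kappa t^2$. So all but finitely many curves cross the extreme mass.

\subsection{Formulation of the problem}

We put Newton's constant equal to one. The unknowns are a Lorentzian metric $g$, a unitary connection $A$ on a Hermitian bundle $E$ of rank two, and a section $\Phi$ of $E$. The Einstein--Weinberg--Salam equations are the Euler--Lagrange equations of
\begin{equation}\label{act}
\int\Big(\frac{\Scal}{16\pi}-\frac12|F_A|^2-|d_A\Phi|^2-b\big(|\Phi|^2-v_0^2\big)^2\Big)dv_g .
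\end{equation}
The norm on $\mathfrak u(2)$ is $|\xi|^2=e_1^{-2}|\tr\xi|^2+2e_2^{-2}\tr(\xi_0^*\xi_0)$, where $\xi_0$ is the trace-free part of $\xi$. The constants $e_1,e_2,b,v_0$ are positive. The trace of the Einstein equation reads
\begin{equation}\label{scal}
\Scal=16\pi\Big(|d_A\Phi|^2+2b\big(|\Phi|^2-v_0^2\big)^2\Big).
\end{equation}

By a \emph{static black hole} we mean a solution on $\R\times(0,\infty)\times S^2$ with these properties.
\begin{itemize}
\item The metric is $-N^2(dx^0)^2+g_3$, where $N>0$, $g_3$, $A$ and $\Phi$ are defined on the spatial factor.
\item The metric $g_3$ is asymptotically flat, $N\to1$ and $|\Phi|\to v_0$ at infinity.
\item The solution extends analytically through a bifurcate Killing horizon of $\partial_0$, with bifurcation surface $S^2$.
\end{itemize}
We write $M$ for the ADM mass, $\kappa>0$ for the surface gravity and $\cA$ for the area of the horizon. The \emph{magnetic charge} is the degree $n$ of $E$ over $S^2$.

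\subsection{Reissner--Nordstr\"om solution, mode equation}

Let $E=\mathcal O(n)\oplus\mathbb C$ with $n>0$. Let $A_0$ be the sum of the rotation-invariant connection on $\mathcal O(n)$ and the trivial one, and let $\Phi_0=(0,v_0)$. Then $d_{A_0}\Phi_0=0$. The stabilizer of $\Phi_0$ is generated by $\xi_*=\operatorname{diag}(i,0)$, which is the electromagnetic direction. Put
$$
Q^2=\pi n^2(e_1^{-2}+e_2^{-2}),\qquad m^2=e_2^2v_0^2/2 ,
$$
so that $m$ is the mass of the $W$ boson. The pair $(A_0,\Phi_0)$ and the metric
$$
-f(dx^0)^2+\frac{dr^2}{f}+r^2d\Omega^2,\qquad f=1-\frac{2M}r+\frac{Q^2}{r^2},
$$
form a static black hole for each $M>Q$. The extreme solution has $M=Q$.

We choose the unit of length so that $Q=1$. The branch is parametrized by the distance $\ep>0$ between the roots of $f$:
$$
M=\sqrt{1+\ep^2/4},\qquad r_+=M+\frac\ep2,\qquad
\kappa=\frac{\ep}{2r_+^2}=K(r_+),\qquad K(r):=\frac{1-r^{-2}}{2r}.
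$$
We write $L=\log(1/\ep)$. Bifurcation will be governed by the equation
\begin{equation}\label{mode}
S(\ep)w:=-(fw')'+Vw=0\quad\text{for }r>r_+,\qquad V=m^2-\frac n{2r^2},
\end{equation}
where $w$ is regular at $r_+$ and decays at infinity.

\subsection{Passage to a fixed Riemannian manifold}

Put $r=M+\frac\ep2\cosh y$ and $\theta=i\kappa x^0$. Regard $(y,\theta)$ as polar coordinates on $\R^2$. The metric becomes
\begin{equation}\label{gep}
g_\ep=\frac{r_+^4\sinh^2y}{r^2}\,d\theta^2+r^2(dy^2+d\Omega^2),
\end{equation}
which is an analytic Riemannian metric on $\cM=\R^2\times S^2$. The region $1\le y\le L$ is the throat.

Conversely, take an analytic $O(2)$-invariant solution on $\cM$ of the Riemannian field equations, asymptotic to $(g_\ep,A_0,\Phi_0)$. Near $y=0$ its fields are combinations of $dy^2+y^2d\theta^2$, $y\,dy$ and tensors on $S^2$, with coefficients analytic in $y^2$. So the substitution $\theta=i\kappa x^0$ gives a static black hole with bifurcation surface $\{y=0\}$ and surface gravity $\kappa(\ep)$. From now on we work on $\cM$, and $I$ denotes the Riemannian version of minus the functional \eqref{act}.

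\subsection{Assumptions}

Throughout the paper we assume that
\begin{equation}\label{ass}
n\ge5\qquad\text{and}\qquad \nu^2:=\frac n2-\frac14-m^2Q^2>0 .
\end{equation}
For the measured values of the constants, $m^2Q^2\approx1.4\cdot10^{-33}n^2$. Thus \eqref{ass} holds for $5\le n\le10^{32}$.

The letters $c$ and $C$ denote positive constants which may depend on $n$ and the couplings, but not on $\ep$.

\section{Bifurcation analysis}

In this section we write the problem as an elliptic equation and split its Fr\'echet derivative into three blocks. We then show that two of them are invertible uniformly as $\ep\to0$. The third is $S(\ep)$.

\subsection{Symmetry class and function spaces}

Let $z$ be a stereographic coordinate on $S^2$. The holomorphic $\mathcal O(n)$-valued one-forms are $p(z)dz$, where $p$ is a polynomial of degree at most $n-2$.

Rotations of $S^2$ lift to unitary maps of $\mathcal O(n)$ preserving the connection, and reflections lift to antiunitary ones. The lifts are unique up to a constant phase. We extend them to the second summand of $E$ by the identity and by complex conjugation, respectively. They then preserve the action and the background solution. Choose lifts of $z\mapsto e^{2\pi i/(n-2)}z$, $z\mapsto1/z$ and $z\mapsto\bar z$ which send $p(z)$ to
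$$
p(e^{2\pi i/(n-2)}z),\qquad z^{n-2}p(1/z),\qquad \overline{p(\bar z)} .
$$
They generate a finite group $\Gamma$. The $\Gamma$-invariant holomorphic forms are the real multiples of
$$
\omega=c_\omega(1+z^{n-2})dz,
$$
where $c_\omega>0$ is fixed by $2e_2^{-2}\int_{S^2}|\omega|^2=1$.

A field is \emph{admissible} if it is invariant under $O(2)$ and $\Gamma$. Let $\ell$ be the degree of spherical harmonics. We shall use two facts.
\begin{itemize}
\item[(a)] Admissible tensors have no component with $\ell=1$, because the rotations in $\Gamma$ fix no non-zero vector of $\R^3$.
\item[(b)] Admissible functions and one-forms with values in $\R\xi_*$ have no component with $\ell=0$, because conjugation changes the sign of $\xi_*$.
\end{itemize}

We look for solutions $(g_\ep,A_0,\Phi_0)+u$ with admissible $u=(h,\xi,\phi)$. The \emph{massless part} $u_0$ consists of $h$ and the component of $\xi$ along $\xi_*$. The \emph{massive part} $u_1$ consists of $\phi$ and the component of $\xi$ orthogonal to $\xi_*$. With $x=\cosh y$ we put
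\begin{equation}\label{wts}
\varpi_0=x^{-1/2}r^{-1/4},\qquad \varpi_1=x^{-1/2}r^{-4}.
\end{equation}
For fixed $\ep$ these weights decay like $r^{-3/4}$ and $r^{-9/2}$.

The norm of the space $\cX$ is the supremum over $p\in\cM$ of the sum of two terms:
\begin{itemize}
\item $\varpi_0(p)^{-1}$ times the scale-invariant $C^{3,1/2}$ norm of $u_0$ on the ball of radius $r(p)/10$ about $p$;
\item $\varpi_1(p)^{-1}$ times the $C^{3,1/2}$ norm of $u_1$ on the ball of radius $1/10$ about $p$.
\end{itemize}
Where a ball wraps around the $\theta$-circle, we unwind the circle. The space $\cY$ is defined in the same way with $C^{1,1/2}$ norms and the weights $r^{-2}\varpi_0$ and $\varpi_1$. For $\ep\le1$ the $j$th derivatives of the curvatures of $g_\ep$ and $A_0$ are bounded by $C_jr^{-2-j}$. Hence Schauder estimates hold in these norms with uniform constants.

\subsection{Formulation of the bifurcation equation}

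We use the fibre norm $|h|^2+|\xi|^2+2|\phi|^2$ and the volume form of $g_\ep$. Let $\mathcal E(\ep,u)$ be the gradient of $I$, and let $H=D_u\mathcal E(\ep,0)$. A vector field $X$ and an infinitesimal gauge transformation $\zeta$ act on the perturbed fields $(g,A,\Phi)$ by
$$
G_u(X,\zeta)=\big(\mathcal L_Xg,\ i_XF_A+d_A\zeta,\ i_Xd_A\Phi-\zeta\Phi\big).
$$
We write $G$ for this operator at $u=0$. The invariance of $I$ gives
\begin{equation}\label{noe}
G_u^*\mathcal E(\ep,u)=0,\qquad G^*H=0,\qquad HG=0 .
\end{equation}
The bifurcation equation is
\begin{equation}\label{bif}
\mathcal P(\ep,u):=\mathcal E(\ep,u)+GG^*u=0 .
\end{equation}
Its Fr\'echet derivative $P=H+GG^*$ at $u=0$ is formally self-adjoint. It is elliptic, because the kernel of the symbol of $H$ is the range of the symbol of $G$.

\begin{lemma}\label{Lmap}
Let $\cX$ and $\cY$ be defined by means of $g_{\ep}$, $\ep\le1$. The map $(\mu,u)\mapsto\mathcal P(\ep(1+\mu),u)\in\cY$ extends holomorphically to the complex domain $|\mu|<c$, $\|u\|_{\cX}<c$. There it is bounded by $C\|u\|_{\cX}$.
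\end{lemma}

\begin{proof}
By \eqref{gep}, $g_{\ep(1+\mu)}$ is holomorphic in $\mu$ and differs from $g_\ep$ by $O(|\mu|)$ in all the local scale-invariant norms. The operator $\mathcal P$ is analytic in the $2$-jet of $u$ and vanishes at $u=0$. Both weights are bounded.

If $u_1=0$, the system reduces to the Einstein--Maxwell equations. So every term of the massive equations contains a massive factor, and is $O(\varpi_1)$.

In the massless equations, each purely massless term contains two derivatives, where $F_{A_0}$ counts as one derivative and the Riemann tensor as two. Such a term is $O(r^{-2}\varpi_0)$. The remaining terms are $O(\varpi_1)$ on balls of unit size. Passing to balls of radius $r/10$ costs a factor $r^{3/2}$, and $r^{3/2}\varpi_1\le Cr^{-2}\varpi_0$.
\end{proof}

\subsection{Splitting of the Fr\'echet derivative}

The off-diagonal entry of $\xi$ is an $\mathcal O(n)$-valued one-form $W$. Let $\cX_W\subset\cX$ consist of the fields with $W=w(y)\omega$, $w$ real, and with all other components zero. Let $\cX_1$ consist of the massive fields for which $W$ is orthogonal to the holomorphic forms on every sphere. Let $\cX_0$ be the space of massless fields. Then $\cX=\cX_0\oplus\cX_1\oplus\cX_W$, with uniformly bounded projections. We split $\cY$ in the same way.

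\begin{proposition}\label{Psplit}
With respect to this decomposition, $P=P_0\oplus P_1\oplus S(\ep)$. Here $P_0$ is the corresponding operator for the Einstein--Maxwell equations. The operator $P_1$ is $\nabla^*\nabla$ plus a bounded potential, and
\begin{equation}\label{pos}
(P_1u,u)_{L^2}\ge c\|u\|_{L^2}^2 .
\end{equation}
\end{proposition}

\begin{proof}
Since $d_{A_0}\Phi_0=0$ and $F_{A_0}$ is a multiple of $\xi_*$, the Hessian has no terms coupling $u_0$ to $u_1$. The same is true of $|G^*u|^2$.

The terms coupling $\xi$ to $\phi$ in $2|d_{A_0}\phi+\xi\Phi_0|^2$ and in $|G^*u|^2$ cancel after integration by parts. What remains for $\phi$ is $2|d_{A_0}\phi|^2$ and a positive definite mass term. The mass comes from the potential in the direction of $\Phi_0$, and from $|G^*u|^2$ in the other three directions. The diagonal massive component of $\xi$ has the Hodge Laplacian plus a positive constant.

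The quadratic form for $W$ is $4e_2^{-2}$ times
\begin{equation}\label{Wform}
\int\Big(|d_{A_0}W|^2+|d_{A_0}^*W|^2+m^2|W|^2+\frac n{2r^2}\big(|W^{0,1}|^2-|W^{1,0}|^2\big)\Big)dv ,
\end{equation}
where $W^{1,0}$ and $W^{0,1}$ are the parts of $W$ tangent to the spheres. Rotations act on the holomorphic forms with spin $n/2-1$, and on the other modes of $W$ with larger spins. So the operator preserves $\cX_W$ and $\cX_1$.

The form $\omega$ is closed, coclosed and of type $(1,0)$. Hence on $\cX_W$ the expression \eqref{Wform} is a multiple of $\int(fw'^2+Vw^2)dr$, and the operator is $S(\ep)$.

On a fixed sphere, the tangential part of $|d_{A_0}W|^2$ and the last term of \eqref{Wform} together form the Yang--Mills Hessian of $S^2$. This Hessian does not change when $d_{A_0}\varphi$ is added to $W$, and it is evidently non-negative on $(0,1)$-forms. If $W$ is orthogonal to the holomorphic forms, the Hodge decomposition gives $W^{1,0}=\partial_{A_0}\varphi$. Then the tangential part of $W-d_{A_0}\varphi$ has type $(0,1)$. Thus \eqref{Wform} is at least $m^2\|W\|_{L^2}^2$ on $\cX_1$.
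\end{proof}

\subsection{Limit problems}

As $\ep\to0$, the metrics $g_\ep$ have three limits in which $r$ stays bounded at the base point. All of them have the form
\begin{equation}\label{model}
\frac D{r^2}d\tau^2+\frac{r^2}Ddx^2+r^2d\Omega^2 ,
\end{equation}
where $\tau$ and $x$ are constant multiples of $\theta$ and $\cosh y$:
\begin{itemize}
\item[(I)] near the horizon, $D=x^2-1$, $r=1$, $x\ge1$, and $\tau$ is $2\pi$-periodic;
\item[(II)] in the throat, $D=x^2$, $r=1$, $x>0$;
\item[(III)] outside the throat, $D=x^2$, $r=1+x$, $x>0$.
\end{itemize}
The end $x\to\infty$ of (III) is asymptotically flat. The other ends will be called \emph{throat ends}. On the models we define weights by \eqref{wts}, and integrals are taken per unit $\tau$. Proposition \ref{Psplit} holds there with the same proof for $P_0$ and $P_1$.

In a throat end the volume element is comparable to $dx\,d\Omega$, and $|\nabla\log x|$ is bounded. If a cut-off function $\eta$ is linear in $\log x$ on an interval of length $T$, then
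\begin{equation}\label{cut}
\int|\nabla\eta|^2x^{-1}dv=O(1/T).
\end{equation}
This is the reason for the exponent $-1/2$ in \eqref{wts}.

\begin{lemma}\label{Lghost}
On $(\cM,g_\ep)$ or on one of the models, let $Z=(X,\varphi\xi_*)$ be admissible. If $G^*GZ=0$ and $|Z|\le Cr\varpi_0$, then $Z=0$.
\end{lemma}

\begin{proof}
In an asymptotically flat end, $G^*G$ differs from a homogeneous elliptic operator with constant coefficients on $\R^3$ by terms $O(r^{-1})\nabla^2+O(r^{-2})\nabla+O(r^{-3})$. Since $Z=O(r^{1/4})$, the theory of weighted spaces \cite{LM} shows that $Z$ is a constant plus $O(r^{-3/4})$. The constant vanishes by (a) and (b).

Testing the equation with $\eta^2Z$ gives
$$
\int\eta^2|GZ|^2\le C\int|\nabla\eta|^2|Z|^2 .
$$
We use \eqref{cut} in throat ends and a dyadic cut-off in a flat end, and conclude that $GZ=0$.

So $X$ is a Killing field which is independent of $\tau$ and has no $\tau$-component. It annihilates $g_{\tau\tau}$, and is therefore tangent to the spheres. By (a), $X=0$. Then $\varphi$ is constant, and it vanishes by (b).
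\end{proof}

\begin{proposition}\label{Plim}
On each model and for $i=0,1$, an admissible solution of $P_iu=0$ with $|u|\le C\varpi_i$ is zero.
\end{proposition}

\begin{proof}
For $i=1$, \eqref{pos} gives
$$
c\int\eta^2|u|^2\le(P_1(\eta u),\eta u)=\int|\nabla\eta|^2|u|^2 ,
$$
and the right-hand side tends to zero for the cut-offs above.

Let $i=0$. By elliptic regularity, $|\nabla^ju|\le C_jr^{-j}\varpi_0$. By \eqref{noe}, $G^*G(G^*u)=0$. So Lemma \ref{Lghost} gives $G^*u=0$, and hence $Hu=0$. We may assume that $u$ has a single degree $\ell$, and $\ell\ne1$ by (a). It is enough to prove that
\begin{equation}\label{pure}
u=GZ\qquad\text{with}\qquad|Z|\le Cr\varpi_0 .
\end{equation}
Indeed, after averaging $Z$ over $\Gamma$ we can apply Lemma \ref{Lghost} again.

Normalize the Maxwell field $F$ so that its background value is the area form of the unit sphere. Write the metric as $e^{2U}d\tau^2+e^{-2U}\gamma$ and define the magnetic potential by $d\chi=e^{2U}{*_\gamma}F$. The static Einstein--Maxwell equations are
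\begin{equation}\label{EM}
\begin{gathered}
\Delta_\gamma U=e^{-2U}|d\chi|^2,\qquad \operatorname{div}_\gamma(e^{-2U}d\chi)=0,\\
\Ric_\gamma=2\,dU\otimes dU-2e^{-2U}d\chi\otimes d\chi .
\end{gathered}
\end{equation}
On the models, $e^{2U}=D/r^2$, $\gamma=dx^2+D\,d\Omega^2$ and $\chi'=r^{-2}$. The function $\beta=DU'$ satisfies
\begin{equation}\label{beta}
\beta'=r^{-2},\qquad\beta^2-e^{2U}=\delta ,
\end{equation}
where $\delta=1$ in (I) and $\delta=0$ otherwise. Dots will denote first variations.

\smallskip
\emph{The case $\ell\ge2$.} We use the gauge of Regge \& Wheeler \cite{ReW}; compare \cite{Kod}. Subtracting $G(X,0)$, we remove the trace-free part of $h$ on the spheres and the gradient part of its mixed components. The field $X$ is found algebraically from $h$ and $\nabla h$. So it is smooth, and the bound $|X|\le Cr\varpi_0$ holds.

For each spherical harmonic $Y$, with $\lambda=\ell(\ell+1)$, we are left with
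$$
\dot U=U_1Y,\qquad\dot\chi=\chi_1Y,\qquad
\dot\gamma=k_0Y\,dx^2+kYD\,d\Omega^2+k_1\,dx\odot{*}dY .
$$
The trace-free spherical part of the Ricci equation gives $k_0=0$. The divergence-free part of its mixed components gives $(\lambda-2)k_1=0$, and their gradient part gives
$$
k'=-4p/D,\qquad p:=\beta U_1-\chi_1 .
$$
The first two equations of \eqref{EM} become
\begin{align}
(DU_1')'-\lambda U_1+\beta k'&=2\chi_1'-2r^{-2}U_1,\label{U1}\\
(D\chi_1')'-2\beta\chi_1'-\lambda\chi_1&=e^{2U}(2U_1'-k').\nonumber
\end{align}
We have $Dp'=e^{2U}U_1+\beta DU_1'-D\chi_1'$. Differentiating and using \eqref{beta}, we obtain
\begin{equation}\label{peq}
(Dp')'=\lambda p-\delta k'=\Big(\lambda+\frac{4\delta}D\Big)p .
\end{equation}

The angular components of $d\dot\chi$ show that $|\chi_1|\le Ce^U\varpi_0$. Hence $p=O(x^{1/2})$ in throat ends and $p=O(x^{-3/4})$ in the flat end. In every end the solutions of \eqref{peq} behave like $x^\ell$ and $x^{-\ell-1}$, so $p$ tends to zero there. In (I) the function $p$ is smooth at $x=1$, and \eqref{peq} forces $p(1)=0$. By the maximum principle, $p=0$.

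Thus $k$ is constant, and the spherical trace of the Ricci equation gives $(\lambda-2)k=0$. Moreover $\chi_1=\beta U_1$, and \eqref{U1} reduces to
$$
(r^2U_1')'=\lambda r^2U_1/D .
$$
In throat ends the solutions behave like $x^{\ell+1}$ and $x^{-\ell}$, while $U_1=O(x^{-1/2})$. So $U_1$ tends to zero there, as it does in the flat end. In (I) the equation forces $U_1(1)=0$. Hence $U_1=0$.

We have shown that $h=0$ and $\dot F=0$ in this gauge. The remaining one-form is $d\varphi$, and its angular part determines $\varphi$ with $|\varphi|\le Cr\varpi_0$. This proves \eqref{pure}.

\smallskip
\emph{The case $\ell=0$.} By (b), only $h$ is present. Put
$$
X=\frac12\Big(\int\dot\gamma_{xx}\,dx\Big)\partial_x ,
$$
where the integration starts at the left endpoint. Then $|X|\le Cr\varpi_0$, and $h-\mathcal L_Xg$ is a variation of the functions $D$ and $r$ in \eqref{model}. It satisfies $|\dot D|\le CD\varpi_0$ and $|\dot r|\le Cr\varpi_0$. For the metrics \eqref{model} the field equations imply
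$$
r''=0,\qquad D''=2,\qquad (Dr'/r)'=1-r^{-2}.
$$
So $\dot r$ and $\dot D$ are affine functions of $x$.

In (II) the bounds force both to vanish. In (I) the bound gives $\dot r=0$, and smoothness at $x=1$ then requires $\dot D=O((x-1)^2)$, so $\dot D=0$. In (III) the bound at $x=0$ gives $\dot D=0$, and the bound at infinity shows that $\dot r$ is constant. The linearization of the third equation at $x=0$ gives $\dot r=0$. Again \eqref{pure} follows.
\end{proof}

\subsection{Uniform solvability}

\begin{proposition}\label{Punif}
For small $\ep$ and $i=0,1$, the operator $P_i:\cX_i\to\cY_i$ is invertible and $\|P_i^{-1}\|\le C$.
\end{proposition}

\begin{proof}
For fixed $\ep$ both operators are Fredholm of index zero. For $P_1$ this follows from \eqref{pos}. For $P_0$ it follows from \cite{LM} and formal self-adjointness, since the decay rate $3/4$ lies between the exceptional values $0$ and $1$. It remains to prove a uniform a priori estimate. We use the blow-up argument customary in gluing constructions.

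Suppose that $\ep_j\to0$, $\|u_j\|_{\cX}=1$ and $\|P_iu_j\|_{\cY}\to0$. By the Schauder estimates there are points $p_j$ with $|u_j(p_j)|\ge c\varpi_i(p_j)$. Divide $u_j$ by $\varpi_i(p_j)$ and pass to a subsequence.

Assume first that $r(p_j)$ is bounded. Then one of three things happens: $y(p_j)$ is bounded; both $y(p_j)$ and $L_j-y(p_j)$ tend to infinity; or $L_j-y(p_j)$ is bounded. The limit is a non-zero admissible solution on (I), (II) or (III), respectively, and it is bounded by $C\varpi_i$. This contradicts Proposition \ref{Plim}.

Assume now that $r(p_j)\to\infty$. For $i=0$, rescaling by $r(p_j)$ gives a non-zero solution of a homogeneous elliptic system of second order with constant coefficients on $\R^3\setminus\{0\}$. It is bounded by $Cr^{-3/4}$. The singularity is removable, and Liouville's theorem gives a contradiction. For $i=1$, translation gives a non-zero bounded solution on $\R^3$ of $-\Delta u+Bu=0$ with a constant matrix $B>0$. This is also impossible.
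\end{proof}

\section{On negative eigenvalues of the spectral problem (\ref{mode})}

The operator $S(\ep)$ is self-adjoint in $L^2(r_+,\infty)$, with essential spectrum $[m^2,\infty)$ and quadratic form
$$
q(w)=\int_{r_+}^\infty(fw'^2+Vw^2)\,dr .
$$
The following theorem is the counterpart of \cite[Theorem 3.1]{Ko}.

\begin{theorem}\label{Tneg}
{\rm(i)} As $\ep\to0$, the number of negative eigenvalues of $S(\ep)$ is $\nu L/\pi+O(1)$.

{\rm(ii)} The values of $\ep$ for which $S(\ep)$ has a kernel form a sequence $\ep_1>\ep_2>\cdots$, and
$$
L_k:=\log(1/\ep_k)=k\pi/\nu+O(1).
$$
The kernel is spanned by a function $w_k$ with $w_k(r_+)=1$. For large $k$, the corresponding field $\Psi_k\in\cX_W$ satisfies $\|\Psi_k\|_{\cX}\le C$.

{\rm(iii)} For large $k$,
\begin{equation}\label{vth}
\vartheta_k:=-V(r_+)-2\kappa r_+\int_{r_+}^\infty\frac{w_k'^2}{r}\,dr\ \ge c .
\end{equation}
\end{theorem}

We first describe solutions in the throat. The theorem is proved in Sect.~\ref{Sproof}.

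\subsection{Some estimates for solutions}

In the variable $y$,
\begin{equation}\label{Sy}
Sw=-\frac1{\sinh y}\Big(\frac{\sinh y}{r^2}w_y\Big)_y+Vw .
\end{equation}
Fix $r_0$, independent of $\ep\le1$, such that $V>0$ and $S(r^{-7/2})\ge\frac12m^2r^{-7/2}$ for $r\ge r_0$. The point $r=r_0$ corresponds to $y_0=L+O(1)$.

On $[1,y_0]$ the quantities $r-1$ and $r_y$ are $O(e^{y-L})$. So for $\widetilde w=e^{y/2}w$ the equation $Sw=\psi$ takes the form
\begin{equation}\label{osc}
\widetilde w_{yy}+\nu^2\widetilde w=O\big(e^{-2y}+e^{y-L}\big)\big(|\widetilde w|+|\widetilde w_y|\big)-r^2e^{y/2}\psi .
\end{equation}
The coefficient of the error term has a bounded integral over $[1,y_0]$.

\begin{lemma}\label{Lode}
Let $\ep$ be small. Suppose that $Sw=\psi$, that $w$ is regular at $r_+$ and tends to zero at infinity, and that $|\psi|\le Br\varpi_1$. Then
$$
|w|\le C\big(|w(r_+)|+LB\big)\,r\varpi_1 .
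$$
\end{lemma}

\begin{proof}
On $[0,1]$, integrating \eqref{Sy} from $y=0$ gives a Volterra equation with a uniformly bounded kernel. Hence $|w|+|w_y|\le C(|w(r_+)|+B)$ there. On $[1,y_0]$ we have $|r^2e^{y/2}\psi|\le CB$. Gronwall's inequality applied to \eqref{osc} gives $|\widetilde w|\le C(|w(r_+)|+LB)$. For $r\ge r_0$ the weight $r\varpi_1$ is comparable to $\ep^{1/2}r^{-7/2}$, and the maximum principle applies with this barrier.
\end{proof}

\subsection{Proof of Theorem \ref{Tneg}}\label{Sproof}

(i) By Sturm's theorem, the number of negative eigenvalues is the number of zeros of the solution of $Sw=0$ regular at $r_+$. This solution has a bounded number of zeros in $y\le1$ and at most one in $r\ge r_0$. By \eqref{osc}, the Pr\"ufer angle of $\widetilde w$ increases by $\nu L+O(1)$ on $[1,y_0]$.

(ii) Put $s=r/r_+$. Since the second root of $f$ is $1/r_+$,
\begin{equation}\label{qs}
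r_+q(w)=\int_1^\infty\Big(\frac{(s-1)(s-r_+^{-2})}{s^2}w_s^2+\Big(m^2r_+^2-\frac n{2s^2}\Big)w^2\Big)ds .
\end{equation}
This form is strictly increasing in $r_+$, and it is positive for large $r_+$. Its discrete eigenvalues are simple and continuous in $r_+$. By (i), the $k$th of them therefore vanishes at exactly one value $\ep_k$, and $L_k=k\pi/\nu+O(1)$. A non-zero regular solution does not vanish at $r_+$. The bound for $\Psi_k$ follows from Lemma \ref{Lode} and the Schauder estimates.

(iii) We compute $\partial q(w_k)/\partial r_+$ in two ways. Since $q(w_k)=0$ and $w_k$ is a critical point of $q$, the answer does not depend on which variable is kept fixed.

At fixed $r$ we have $\partial f/\partial r_+=-2\kappa r_+/r$, and the derivative equals $\vartheta_k$. At fixed $s$, \eqref{qs} gives
$$
r_+\vartheta_k=\int_1^\infty\Big(\frac{2(s-1)}{r_+^3s^2}(w_k)_s^2+2m^2r_+w_k^2\Big)ds
\ \ge\ c\int_0^1\frac{\cosh y-1}{\sinh y}\,(w_k)_y^2\,dy .
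$$
As $k\to\infty$, the functions $w_k$ converge in $C^1[0,1]$ to the regular solution of
$$
w_{yy}+\coth y\,w_y+(\nu^2+\tfrac14)w=0,\qquad w(0)=1 .
$$
This solution is not constant, and \eqref{vth} follows. \qed

\section{Symmetry-breaking bifurcations}

Theorem \ref{Tneg} supplies infinitely many bifurcation points. We now estimate the length of the bifurcating curves, follow the mass along them, and determine their Killing fields. The index $k$ is large, and the spaces $\cX$, $\cY$ are those of $g_{\ep_k}$.

\subsection{The bifurcating curves}

Let $\cX'$ be the subspace of $\cX$ on which the $\cX_W$-component vanishes at $y=0$. Let $\dot P$ and $\dot S$ denote $\ep\,\partial_\ep P$ and $\ep\,\partial_\ep S$ at $\ep=\ep_k$, the derivatives being taken at fixed $y$.

\begin{lemma}\label{Laug}
The operator $\R\times\cX'\to\cY$, $(\mu,v)\mapsto\mu\dot P\Psi_k+Pv$, is invertible. Its inverse has norm at most $CL_k^2$.
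\end{lemma}

\begin{proof}
By Propositions \ref{Psplit} and \ref{Punif}, we only need to solve
$$
\mu\dot Sw_k+Sw=\psi,\qquad w(r_+)=0,
$$
for $\psi$ of unit norm in $\cY_W$. By the Fredholm alternative there is exactly one solution when $\mu$ makes $\psi-\mu\dot Sw_k$ orthogonal to $w_k$, and there is none otherwise.

We have $q(w)=\frac\ep2\int wSw\,\sinh y\,dy$. So Theorem \ref{Tneg} gives
$$
\int w_k\dot Sw_k\,\sinh y\,dy=2\vartheta_k\frac{dr_+}{d\ep}\ge c,\qquad
\Big|\int w_k\psi\,\sinh y\,dy\Big|\le C\int r^{-6}dy\le CL_k .
$$
Thus $|\mu|\le CL_k$. Lemma \ref{Lmap} shows that $\|\dot P\Psi_k\|_{\cY}\le C$. Now Lemma \ref{Lode} with $B=CL_k$ and the Schauder estimates give the bound for $w$.
\end{proof}

\begin{proposition}\label{Pcurve}
There are holomorphic functions $\mu(t)$ and $v(t)\in\cX'$ on the disc $|t|\le cL_k^{-4}$, real for real $t$, such that
\begin{equation}\label{small}
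|\mu(t)|+\|v(t)\|_{\cX}\le CL_k^2|t|
\end{equation}
and the pair
$$
\ep(t)=\ep_k(1+\mu(t)),\qquad u(t)=t(\Psi_k+v(t))
$$
solves \eqref{bif}. The function $\mu$ and the metric are even in $t$. For real $t$ these fields define a static black hole of charge $n$ with surface gravity $\kappa(\ep(t))$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lmap}, the map
$$
(t,\mu,v)\mapsto t^{-1}\mathcal P\big(\ep_k(1+\mu),\,t(\Psi_k+v)\big)
$$
is holomorphic and uniformly bounded on a ball of fixed radius. It vanishes at the origin, and its derivative in $(\mu,v)$ there is the operator of Lemma \ref{Laug}. The Cauchy estimates bound its second derivatives. So for $|t|\le cL_k^{-4}$ the contraction principle gives a unique solution in a ball of radius comparable to $L_k^{-2}$. It is holomorphic in $t$ and satisfies \eqref{small}.

The constant gauge transformation $\operatorname{diag}(-1,1)$ preserves \eqref{bif} and the metric, and changes the sign of $\Psi_k$. Evenness follows by uniqueness.

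It remains to remove the gauge term. Put $Z=G^*u(t)$. By \eqref{noe} and \eqref{bif}, $G_u^*GZ=0$. Consider $G^*G$ as a map from $C^{2,1/2}$ to $C^{0,1/2}$, with the weights of $\cX$ and $\cY$. It is Fredholm of index zero. It is injective on the massless parameters by Lemma \ref{Lghost}. On the remaining ones it is $d_{A_0}^*d_{A_0}$ plus a positive definite mass term. Hence it is invertible.

The count of terms in Lemma \ref{Lmap} shows that $G_u^*G-G^*G$ has norm $O(\|u\|_{\cX})$. So for fixed $k$ we get $Z=0$ when $t$ is small enough. Since $Z$ is holomorphic in $t$, it vanishes on the whole disc. Thus $\mathcal E(\ep(t),u(t))=0$.

Equation \eqref{bif} is an analytic elliptic system, so its solutions are real analytic \cite{Mo}. The metric approaches $g_{\ep(t)}$ at the rate $r^{-3/4}$, and the energy density is $O(r^{-7/2})$. Hence the solution is asymptotically flat with finite ADM mass.
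\end{proof}

\subsection{Estimates of the area and the mass}

Let $\cA(t)$ and $M(t)$ be the horizon area and the mass along the $k$th curve.

\begin{proposition}\label{Pmass}
For $0<t\le L_k^{-9}$ we have $M'(t)\le-c\,\ep_kt$.
\end{proposition}

\begin{proof}
The functions $\mu$ and $\cA$ are even and holomorphic on the disc $|t|\le cL_k^{-4}$. There $|\mu|\le CL_k^{-2}$ and $|\cA|\le C$. By the Cauchy estimates,
\begin{equation}\label{cau}
|\mu(t)|\le CL_k^6t^2,\qquad \cA'(t)=2\cA_2t+O(L_k^{16}t^3)
\end{equation}
for $0<t\le L_k^{-9}$, where $\cA_2$ is the coefficient of $t^2$ in $\cA$.

We compute $\cA_2$. In this paragraph and the next, $k$ is fixed and we work modulo $O(t^3)$. The metric is $g_{\ep(t)}+t^2h_2$, and the area depends only on the spherical mean of $h_2$. This mean solves the spherically symmetric linearized Einstein equations, whose source is the derivative with respect to the metric of the quadratic part of $I$ at $\Psi_k$. The second-order corrections to the matter fields do not contribute, by (b) and because the Hessian does not couple $u_0$ to $u_1$.

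Write the averaged metric as
$$
\sigma^2\widehat f\,d\tau^2+\frac{dr^2}{\widehat f}+r^2d\Omega^2,\qquad
\widehat f=1-\frac{2\widehat M(r)}r,\qquad\sigma(\infty)=1 ,
$$
and let $r_h$ be its horizon radius. With our normalization of $\omega$, the action per unit $\tau$ is, up to boundary terms,
$$
\int\sigma\Big(-\widehat M'+\frac1{2r^2}+t^2\big(\widehat fw_k'^2+Vw_k^2\big)\Big)dr .
$$
Varying $\sigma$ and $\widehat M$, we get
$$
\widehat M'=\frac1{2r^2}+t^2\big(fw_k'^2+Vw_k^2\big),\qquad \frac{\sigma'}{\sigma}=\frac{2t^2w_k'^2}{r}.
$$
The surface gravity equals $\sigma(1-2\widehat M')/(2r)$ at $r=r_h$. Therefore
$$
K\big(r_+(\ep(t))\big)=K(r_h)-t^2\Big(\frac{V(r_+)}{r_+}+2\kappa\int_{r_+}^\infty\frac{w_k'^2}{r}\,dr\Big)
=K(r_h)+\frac{t^2\vartheta_k}{r_+}.
$$

Since $\cA=4\pi r_h^2$ to this order, the first estimate in \eqref{cau} gives
$$
\cA_2=-\frac{8\pi\vartheta_k}{K'(r_+)}+O(\ep_kL_k^6).
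$$
Now $K'(1)=1$, so \eqref{vth} implies $\cA_2\le-c$. By \eqref{cau}, $\cA'(t)\le-ct$ for $0<t\le L_k^{-9}$.

Finally we use the first law \cite{SW}: along a differentiable family of static, purely magnetic black holes on a fixed bundle,
$$
M'(t)=\frac{\kappa}{8\pi}\cA'(t).
$$
It is obtained by integrating the linearized Hamiltonian constraint against the lapse. The boundary terms from the matter vanish at the horizon, where the lapse is zero. At infinity their integrands are $O(r^{-3/4}\cdot r^{-7/4})$, so they vanish there too. Since $\kappa(\ep(t))\ge c\,\ep_k$, the proof is complete.
\end{proof}

\subsection{Killing fields}

\begin{proposition}\label{Pkill}
For $0<t\le L_k^{-9}$, every Killing field of the black hole is a constant multiple of $\partial_0$.
\end{proposition}

\begin{proof}
Let $k\to\infty$, with $t$ in the stated range. By \eqref{small}, the induced metric of the horizon tends to the round metric in $C^3$. Moreover $\|v(t)\|_{\cX}\to0$, so \eqref{scal} shows that, in $C^1$ on the horizon,
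\begin{equation}\label{lim}
t^{-2}\Scal\ \longrightarrow\ 16\pi v_0^2|\omega|^2=\mathrm{const}\cdot\frac{|1+z^{n-2}|^2}{(1+|z|^2)^{n-2}} .
\end{equation}
In particular $\Scal\not\equiv0$.

We claim that for large $k$ no non-zero Killing field of the horizon annihilates $\Scal$. Otherwise, a sequence of normalized fields of this kind would converge to a non-zero rotation field preserving $|\omega|^2$. This field would vanish at the $n-2\ge3$ isolated zeros of $\omega$. But a rotation field has only two zeros.

Now let $X$ be a Killing field of the exterior region. By \cite[Proposition 2.1]{BC}, a Killing field of an asymptotically flat end is asymptotic to a Killing field of Minkowski space, and is zero if it tends to zero. Hence the Killing field $X'=[\partial_0,X]$ tends to a constant spatial vector, and $[\partial_0,X']=0$.

If this vector were non-zero, the orbits of $X'$ through some open set would go to spatial infinity. The function $\Scal$ is constant along them and tends to zero. It would then vanish on an open set, and everywhere by analyticity. So $X'=0$.

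By analyticity, $X$ extends to a neighbourhood of the bifurcation sphere. It commutes with $\partial_0$, so it is tangent to this sphere, which is the zero set of $\partial_0$. By the claim, it vanishes there. At a point of the sphere, $\nabla X$ is then a boost of the normal plane, and hence a multiple of $\nabla\partial_0$. A Killing field is determined by its $1$-jet at a point, so $X$ is the same multiple of $\partial_0$.
\end{proof}

\section{Main theorem}

\subsection{Main result}

We restore the constant $Q$ in the statement.

\begin{theorem}\label{Tmain}
Let $n\ge5$ and $m^2Q^2<n/2-1/4$. Call a static black hole of the Einstein--Weinberg--Salam equations \emph{rotationless} if its only Killing fields are the multiples of $\partial_0$.

{\rm(i)} The Reissner--Nordstr\"om branch of magnetic charge $n$ has infinitely many bifurcation points, which accumulate at the extreme solution. From each of them issues an analytic curve of rotationless static black holes of charge $n$.

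{\rm(ii)} There are infinitely many pairwise non-isometric rotationless static black holes with charge $n$ and mass exactly $Q$. Each of them has a connected, non-degenerate horizon.

{\rm(iii)} There is $c>0$ such that, whenever $0<|M/Q-1|<c$, there are at least
$$
c\log\frac1{|M/Q-1|}
$$
pairwise non-isometric rotationless static black holes with charge $n$ and mass $M$. In particular, such black holes exist with $M<Q$.
\end{theorem}

\begin{remark}
The solutions retain the finite symmetry group $\Gamma$. We make no claim about their stability.
\end{remark}

\subsection{Proof}

Again let $Q=1$. Fix $k_0$ so large that the results of Sect.~4 hold for $k\ge k_0$.

(i) By Theorem \ref{Tneg}, $\ep_k\to0$. For $k\ge k_0$ take the curve of Proposition \ref{Pcurve} with $0<t\le L_k^{-9}$. Its members are rotationless by Proposition \ref{Pkill}.

(ii), (iii) The $k$th curve starts at the mass $M(0)=\sqrt{1+\ep_k^2/4}$. By Proposition \ref{Pmass},
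$$
M(L_k^{-9})\le M(0)-c\,\ep_kL_k^{-18}.
$$
Since $\ep_k=e^{-L_k}$, after increasing $k_0$ we have
$$
M(L_k^{-9})<1-\frac{\ep_k^2}{10},\qquad M(0)>1+\frac{\ep_k^2}{10}.
$$
So for every $M$ with $|M-1|\le\ep_k^2/10$, the $k$th curve contains a rotationless black hole of mass $M$.

By \eqref{small}, the surface gravity of this black hole lies between $\ep_k/4$ and $\ep_k$. It is an isometry invariant, because the static Killing field is unique up to a factor and is normalized at infinity. By Theorem \ref{Tneg}(ii), there is an integer $J$ such that $\ep_{k'}<\ep_k/4$ whenever $k'\ge k+J$. Hence the black holes obtained from the indices $k_0,\,k_0+J,\,k_0+2J,\dots$ are pairwise non-isometric.

For $M=1$ all these indices can be used, which proves (ii). For $M\ne1$ we can use those with $\ep_k^2\ge10|M-1|$. By Theorem \ref{Tneg}(ii), their number is
$$
\frac{\nu}{2\pi J}\log\frac1{|M-1|}+O(1).
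$$
This proves (iii). \qed

\begin{thebibliography}{99}

\bibitem{ACD} M. T. Anderson, P. T. Chru\'sciel, E. Delay, Non-trivial, static, geodesically complete space-times with a negative cosmological constant II. $n\ge5$, arXiv:gr-qc/0401081.

\bibitem{BC} R. Beig, P. T. Chru\'sciel, Killing vectors in asymptotically flat space-times I, J. Math. Phys. 37, 1996.

\bibitem{Bi} P. Bizo\'n, Colored black holes, Phys. Rev. Lett. 64, 1990.

\bibitem{BFM} P. Breitenlohner, P. Forg\'acs, D. Maison, Gravitating monopole solutions II, Nucl. Phys. B 442, 1995.

\bibitem{BDT} B. Buffoni, E. N. Dancer, J. F. Toland, The sub-harmonic bifurcation of Stokes waves, Arch. Ration. Mech. Anal. 152, 2000.

\bibitem{CS} O. Chodosh, Y. Shlapentokh-Rothman, Time-periodic Einstein--Klein--Gordon bifurcations of Kerr, Comm. Math. Phys. 356, 2017.

\bibitem{CCH} P. T. Chru\'sciel, J. L. Costa, M. Heusler, Stationary black holes: uniqueness and beyond, Living Rev. Relativ. 15, 2012.

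\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, Bifurcation from simple eigenvalues, J. Funct. Anal. 8, 1971.

\bibitem{De} E. Delay, Symmetry breaking Poincar\'e--Einstein metrics and non-extendable boundary Killing fields, arXiv:2611.30754, 2026.

\bibitem{DR} M. Durkee, H. S. Reall, Perturbations of near-horizon geometries and instabilities of Myers--Perry black holes, Phys. Rev. D 83, 2011.

\bibitem{GS} A. Gardner, I. M. Sigal, Instability of electroweak homogeneous vacua in strong magnetic fields, Ann. Henri Poincar\'e, 2024.

\bibitem{GV} R. Gervalle, M. S. Volkov, Black holes with electroweak hair, Phys. Rev. Lett. 133, 2024.

\bibitem{HKWX} Q. Han, M. Khuri, G. Weinstein, J. Xiong, Kerr black hole uniqueness, arXiv:2608.23325, 2026.

\bibitem{HRSF} C. Herdeiro, E. Radu, N. Sanchis-Gual, J. A. Font, Spontaneous scalarization of charged black holes, Phys. Rev. Lett. 121, 2018.

\bibitem{ILMS} N. Iqbal, H. Liu, M. Mezei, Q. Si, Quantum phase transitions in holographic models of magnetism and superconductors, Phys. Rev. D 82, 2010.

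\bibitem{Is} W. Israel, Event horizons in static vacuum space-times, Phys. Rev. 164, 1967; Event horizons in static electrovac space-times, Comm. Math. Phys. 8, 1968.

\bibitem{KK} B. Kleihaus, J. Kunz, Static black-hole solutions with axial symmetry, Phys. Rev. Lett. 79, 1997.

\bibitem{Kod} H. Kodama, Perturbative uniqueness of black holes near the static limit in all dimensions, Prog. Theor. Phys. 112, 2004.

\bibitem{Ko} V. Kozlov, The subharmonic bifurcation of Stokes waves on vorticity flow, arXiv preprint, 2022.

\bibitem{KL} V. Kozlov, E. Lokharu, On negative eigenvalues of the spectral problem for water waves of highest amplitude, J. Differential Equations 342, 2023.

\bibitem{LNW} K. Lee, V. P. Nair, E. J. Weinberg, A classical instability of Reissner--Nordstr\"om solutions and the fate of magnetically charged black holes, Phys. Rev. Lett. 68, 1992.

\bibitem{LM} R. B. Lockhart, R. C. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12, 1985.

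\bibitem{Ma} J. Maldacena, Comments on magnetic black holes, J. High Energy Phys. 04, 079, 2021.

\bibitem{Mo} C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, Amer. J. Math. 80, 1958.

\bibitem{Pl} P. I. Plotnikov, Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals, Math. USSR-Izv. 38, 1992.

\bibitem{ReW} T. Regge, J. A. Wheeler, Stability of a Schwarzschild singularity, Phys. Rev. 108, 1957.

\bibitem{RW1} S. A. Ridgway, E. J. Weinberg, Static black hole solutions without rotational symmetry, Phys. Rev. D 52, 1995.

\bibitem{RW2} S. A. Ridgway, E. J. Weinberg, Are all static black hole solutions spherically symmetric?, Gen. Relativity Gravitation 27, 1995.

\bibitem{SWY} J. A. Smoller, A. G. Wasserman, S.-T. Yau, Existence of black hole solutions for the Einstein--Yang/Mills equations, Comm. Math. Phys. 154, 1993.

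\bibitem{SW} D. Sudarsky, R. M. Wald, Extrema of mass, stationarity, and staticity, and solutions to the Einstein--Yang--Mills equations, Phys. Rev. D 46, 1992.

\end{thebibliography}

\end{document}
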